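# Polylogarithmic competitive ratios for online balanced graph partitioning

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online balanced partitioning, $n=k\ell$ processes are kept on $\ell$ servers of capacity $k$, and an algorithm pays for migrations and for communication between servers. It has been open whether a randomized algorithm can be polylogarithmically competitive on arbitrary request sequences. We prove that it can, with any constant resource augmentation. We obtain ratio $O(\varepsilon^{-2}\log^6k)$ with capacity $(2+\varepsilon)k$, and $O_\varepsilon(\log^8 n)$ with capacity $(1+\varepsilon)k$. The best previous ratios were $O_\varepsilon(k\log k)$ and $O_\varepsilon(n\log k)$. Augmentation is necessary: without it, we prove a randomized lower bound of $n^{\Omega(1)}$ and an upper bound of $O(n\log n)$.

## 1. Introduction

There are $\ell\ge2$ servers and a set $V$ of $n=k\ell$ processes, where $k\ge2$. An assignment of processes to servers is *balanced* if every server holds exactly $k$ processes.

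Starting from a given balanced assignment, an online algorithm receives requests $\{u_t,v_t\}\subseteq V$. After each request it may migrate processes, at cost 1 each. It then pays 1 if $u_t$ and $v_t$ are on different servers. The algorithm has *capacity* $K$ if all loads are at most $K$ after the migrations of each step.

Let $\mathrm{OPT}$ be the optimal offline cost using balanced assignments, which may change over time. A randomized algorithm is *strictly $r$-competitive* if its expected cost is at most $r\cdot\mathrm{OPT}$ on every fixed request sequence.

### Previous results

The problem was introduced by Avin et al. [1], who showed that deterministic algorithms have ratio $\Omega(k)$ even with augmentation. The bounds for arbitrary requests are as follows.

| Capacity | Best previous bound | This paper |
|---|---|---|
| $(2+\varepsilon)k$ | $O_\varepsilon(k\log k)$ [1] | $O(\varepsilon^{-2}\log^6k)$ |
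| $(1+\varepsilon)k$ | $O_\varepsilon(n\log k)$ [15] | $O_\varepsilon(\log^8n)$ |
| $k$, upper bound | $O(n^2)$ [1]; $2^{O(k)}\ell$ [3]; $\tilde O(n^{23/12})$ for $\ell=2$ [4] | $O(n\log n)$ |
| $k$, randomized lower bound | $\Omega(\log n)$ [10] | $n^{\Omega(1)}$ |

Polylogarithmic ratios were known only in restricted settings, such as requests along a fixed ring [13, 2] and the learning model [10]. Räcke, Schmid and Zabrodin [14] studied a generalized learning model as a step toward the general problem. They showed that its deterministic ratio is $\Theta(\sqrt k)$ with capacity $(2+\varepsilon)k$. Both [10] and [14] ask whether randomization gives a polylogarithmic ratio in the general model.

### New results

Let $\varepsilon\in(0,1]$.

**Theorem 1.** With capacity $(2+\varepsilon)k$, there is a strictly $O(\varepsilon^{-2}\log^6k)$-competitive randomized algorithm.

**Theorem 2.** With capacity $(1+\varepsilon)k$, there are randomized algorithms with strict competitive ratios

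- (a) $O(\ell^2\varepsilon^{-2}\log^6k)$, which is $O(\varepsilon^{-2}\log^6n)$ for online bisection ($\ell=2$);
- (b) $O_\varepsilon(\log\ell\cdot\log n\cdot\log^6k)$.

**Theorem 3.** With capacity $k$:

- (a) there is an absolute constant $C_0$ such that, for $k\ge\ell^{C_0}$, every randomized algorithm has ratio $\Omega(\ell)$, even if an additive constant is allowed;
- (b) there is a strictly $O(n\log n)$-competitive randomized algorithm.

The upper bounds have no additive term, so they also apply to the generalized learning model of [14]. The algorithms of Theorems 1 and 2 solve a convex program after each request. We do not claim polynomial running time.

The upper bounds extend to migration cost $\alpha\ge1$ with a loss of a factor 2. Pass each request to the unit-cost algorithm independently with probability $1/\alpha$. The expected unit-cost optimum of the sample is at most $1/\alpha$ times the true optimum. A sampled request that is separated on arrival costs the unit-cost algorithm at least 1. Hence our expected cost is at most $2\alpha$ times that algorithm's expected cost, even if requests must be served before migrating.

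### The idea

We run mirror descent by Bregman projections, as in [7, 8], on a fractional partition $d$. The difficulty is to bound the movement cost. We add an auxiliary variable $\phi$ that ranges over a cube, and we output the gradient $f=\nabla_\phi N$ of the regularizer $N$. This gradient changes only through the Lagrange multipliers of the cube, and the usual potential argument pays for their $\ell_1$-norm.

The remaining task is static. We need a jointly convex $N$ whose $\phi$-gradient is a fractional clustering that treats points at distance zero almost identically. We build it from averages of $\phi$ over a random hierarchy of clusters, and prove convexity by a martingale decomposition.

## 2. The labeling theorem

Whenever the optimal solution pays for a request, it can instead swap two processes to join the endpoints, and swap them back afterwards. So we may fix balanced assignments $Z_0,Z_1,\dots$, with $Z_0$ the initial one, such that $Z_t(u_t)=Z_t(v_t)$ for all $t\geq 1$ and the total number of migrations is at most $4\,\mathrm{OPT}$.

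For a balanced $Z$, let $d_Z(a,b)=\mathbf 1[Z(a)\ne Z(b)]$, a vector indexed by unordered pairs. Let $\mathcal D$ be the convex hull of these vectors. Each $d\in\mathcal D$ is a pseudometric with values in $[0,1]$ and $\sum_b(1-d(a,b))=k$. Therefore, for $\rho<1$,
$$|\{b:d(a,b)\le\rho\}|\le k/(1-\rho).\tag{1}$$

For a sequence of maps $\lambda_t:V\to V$, let $\operatorname{ch}(\lambda)$ count the pairs $(t,a)$ with $\lambda_t(a)\ne\lambda_{t-1}(a)$.

**Theorem 4.** Let $\rho_0,\dots,\rho_h\in(0,\frac12]$. There is a randomized online algorithm that maintains $d_t\in\mathcal D$ and labelings $\lambda^0_t,\dots,\lambda^h_t:V\to V$ such that:

1. $d_t(a,\lambda^i_t(a))<\rho_i$ for all $a,i,t$.
2. $\lambda^i_t(u_t)=\lambda^i_t(v_t)$, and the classes of $\lambda^i_0$ are the initial servers.
3. $\sum_i\rho_i\,\mathbb E\operatorname{ch}(\lambda^i)\le O((h+1)\log^6k)\cdot\mathrm{OPT}$.

Sections 3 and 4 prove this theorem. Section 5 packs the label classes onto servers.

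## 3. The regularizer

**Proposition 5.** For every $\rho\in(0,\frac12]$ there are a box $\mathcal B$ and a $C^1$ function $N(\phi,d,\beta)$ that is invariant under permutations of $V$ and convex on
$$\mathcal X=[-1,1]^{V\times V}\times\mathcal D\times\mathcal B.$$
At every point of $\mathcal X$, the gradients $f=\nabla_\phi N$ and $g=\nabla_dN$ satisfy:

- (a) $0\le f(a,c)\le2$ and $\sum_cf(a,c)\ge\frac12$. Also $f(a,c)=0$ if $d(a,c)\ge\rho$.
- (b) If $d(u,v)=0$, then $|f(u,c)-f(v,c)|\le1/(16k^2)$ for all $c$.
- (c) If $\beta$ minimizes $N(\phi,d,\cdot)$ over $\mathcal B$, then $\sum_b|g(a,b)|=O(\rho^{-1}\log^6k)$ for all $a$.

Put $J=\lceil\log_2(4k^2)\rceil$, $p=2J$ and $\omega_j=2^{-j}$. The letter $C$ denotes absolute constants that may change from line to line.

### 3.1 A soft choice of center

For $z\in\mathbb R^V$, define $T=T(z)$ and $x_c\in[0,1]$ by
$$x_c=(z_c-T)_+,\qquad\sum_cx_c^p=1.$$
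The distribution $(x_c^p)$ is the Tsallis analogue of softmax.

The function $T$ is $C^2$ by the implicit function theorem. It is convex because its epigraph $\{(z,\tau):\sum_c(z_c-\tau)_+^p\le1\}$ is convex. It is monotone and commutes with adding constants, so it is 1-Lipschitz in the maximum norm. Also
$$\max z-1\le T<\max z.\tag{2}$$

Suppose at most $2k$ of the $x_c$ are positive. Then $\sigma=\sum_cx_c^{p-1}$ lies in $[1,2]$, by Hölder's inequality. Let dots denote derivatives along a line in $z$, and restrict sums to the support of $x$. Differentiating $\sum_c x_c^p=1$ gives
$$\dot x_c=\dot z_c-\dot T,\qquad \ddot x_c=-\ddot T,\qquad \dot T=\frac1\sigma\sum_cx_c^{p-1}\dot z_c,\qquad\ddot T=\frac{p-1}\sigma\sum_cx_c^{p-2}\dot x_c^2.\tag{3}$$

Define
$$U(z)=T+\frac1{12k}\sum_cx_c^3,\qquad \kappa(x)=x^{p-1}+\frac{x^2}{k}.$$
The number $q=1-\frac1{4k}\sum_cx_c^2$ lies in $[\frac12,1]$. Hence
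$$\ddot U=q\ddot T+\frac1{2k}\sum_cx_c\dot x_c^2\ \ge\ \frac p8\sum_cx_c^{p-2}\dot x_c^2+\frac1{2k}\sum_cx_c\dot x_c^2,\tag{4}$$
$$\frac{\partial U}{\partial z_c}=\frac{q\,x_c^{p-1}}\sigma+\frac{x_c^2}{4k}\in\Big[\tfrac14\kappa(x_c),\,\kappa(x_c)\Big],\qquad\sum_c\kappa(x_c)\le4.\tag{5}$$

### 3.2 Definition of $N$

The box $\mathcal B$ has coordinates $\beta_j(c)\in[0,1]$ for $0\le j\le J$ and $c\in V$. Put
$$z_j(a,c)=\beta_j(c)-\frac{2\,d(a,c)}{\rho\,\omega_j}.$$
Apply Section 3.1 to each row $z_j(a,\cdot)$. This gives $T_j(a)$, $x_j(a,c)$ and a probability distribution $K_j(a,c)=x_j(a,c)^p$ over $c$.

On $\mathcal X$, (2) gives $T_j(a)\ge\beta_j(a)-1\ge-1$. Therefore
$$K_j(a,c)>0\ \Longrightarrow\ d(a,c)<\rho\,\omega_j.\tag{6}$$
By (1), each row has at most $2k$ positive entries, so (4) and (5) apply.

Give each tuple $(a,c_0,\dots,c_J)\in V^{J+2}$ the weight $\prod_jK_j(a,c_j)$. In words, every process independently draws one center at each scale. Write $\int$ for integration against this measure, whose total mass is $n$, and $\|\cdot\|$ for its $L^2$ norm.

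For $0\le j\le J$, let $E_j$ be conditional expectation given $(c_0,\dots,c_j)$. Note that $E_j$ averages over the process $a$. Let $E_{J+1}$ be the identity and let $E_{-1}=0$.

Regard $\phi$ as the function $\phi(a,c_0)$ on tuples. Fix a $C^2$ function $\psi:\mathbb R\to\mathbb R$ equal to $\ln$ on $[\frac12,1]$, and let $F_i=\psi(x_i(a,c_i))$. Define
$$A=\int\phi+\frac18\sum_{j=0}^{J+1}\omega_j\|E_j\phi\|^2,$$
$$B=\sum_{0\le i\le m\le J}\frac{\omega_i^2}{\omega_m}\|F_i-E_mF_i\|^2,\qquad R=\sum_{j=0}^J\omega_j\sum_aU(z_j(a,\cdot)),$$
$$N=A+\Gamma B+\Lambda R-9\Lambda\sum_{j,c}\omega_j\beta_j(c).$$
Here $\Gamma=C_1Jp^2$ and $\Lambda=C_2J^2p^3$. We first choose the absolute constant $C_1$ large, and then $C_2$ large in terms of $C_1$.

The term $A$ produces the clustering, while $B$ and $R$ make the sum convex. The variables $\beta$ act like Sinkhorn scaling factors and keep any one center from being used too heavily. Invariance under permutations of $V$ is clear.

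The functions $A,B,R$ are $C^1$ in $(\phi,z)$ on the whole space. The only terms to check are those of the form $X^2/M$, where $M$ is the mass of a value of $(c_0,\dots,c_j)$ and $X$ is the integral of $\phi$ or $F_i$ over that event. We set such a term to 0 when $M=0$. Both $X$ and $M$ are $C^1$, their gradients vanish where $M=0$, and $X/M$ is locally bounded. So $X^2/M$ is $C^1$, with zero gradient where $M=0$.

We record one geometric fact. Suppose two tuples of positive weight share $(c_0,\dots,c_m)$. By (6), their processes are at distance at most $2\rho\omega_m$. For $i\le m$, their rows of $z_i$ then differ by at most $4\omega_m/\omega_i$ in each entry, and their rows of $x_i$ by at most $8\omega_m/\omega_i$. Thus, on $\mathcal X$,
$$|F_i-E_mF_i|\le C\,\omega_m/\omega_i\qquad(i\le m\le J).\tag{7}$$

### 3.3 Convexity

Take a line segment in $\mathcal X$. Each $z_j(a,c)-T_j(a)$ is concave along it. So the segment splits into finitely many intervals on whose interiors all supports are constant. Since $N$ is $C^1$, it suffices to prove $\ddot N\ge0$ inside each interval.

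On tuples of positive weight, define
$$P_j=\prod_{i\le j}K_i(a,c_i),\qquad s_i=\frac{\dot K_i}{K_i}=\frac{p\,\dot x_i}{x_i},\qquad S_j=\frac{\dot P_j}{P_j},\qquad Q_j=\frac{\ddot P_j}{P_j},$$
with $P_{J+1}=P_J$. We use three nonnegative quantities:
$$H=\sum_{i=0}^J\omega_i\|s_i\|^2,\qquad G=\frac1k\sum_{i=0}^J\omega_i\sum_{a,c}x_i\dot x_i^2,\qquad W=\sum_{i\le m\le J}\frac{\omega_i^2}{\omega_m}\|\dot F_i-E_m\dot F_i\|^2.$$

Given $a$, the $s_i$ are independent with mean zero. So $\|S_j\|^2=\sum_{i\le \min(j,J)}\|s_i\|^2$. Since $\ln P_j$ is concave along the line, $Q_j\le S_j^2$. Since the total mass is constant, $\int Q_j=0$. These facts give
$$\sum_{j=0}^{J+1}\omega_j\|S_j\|^2\le2H,\qquad\int|Q_j|\le2\|S_j\|^2.\tag{8}$$

**The term $R$.** We have $\|s_i\|^2=p^2\sum_{a,c}x_i^{p-2}\dot x_i^2$. So (4) gives
$$\ddot R\ge\frac H{8p}+\frac G2.\tag{9}$$

**The term $B$.** Fix $i\le m$ and let $Y=F_i-E_mF_i$. Then $E_mY=0$, and the derivatives of $E_mF_i$ are functions of $(c_0,\dots,c_m)$. Hence
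$$\int Y\ddot Y=\int Y\ddot F_i,\qquad \|\dot Y\|\ge\|\dot F_i-E_m\dot F_i\|.$$
Differentiating both the measure and the integrand gives
$$(\|Y\|^2)''=\int Q_mY^2+4\int S_mY\dot Y+2\|\dot Y\|^2+2\int Y\ddot F_i.$$
We have $4|S_mY\dot Y|\le\dot Y^2+4S_m^2Y^2$. By (3),
$$\int|\ddot F_i|\le C\int\dot x_i^2+C\sum_a\ddot T_i(a)\le C\|s_i\|^2.$$
Together with (7) and (8), this yields
$$\frac{\omega_i^2}{\omega_m}(\|Y\|^2)''\ge\frac{\omega_i^2}{\omega_m}\|\dot F_i-E_m\dot F_i\|^2-C\omega_m\|S_m\|^2-C\omega_i\|s_i\|^2.$$
Summing over $i\le m$, we get
$$\ddot B\ge W-CJH.\tag{10}$$

**The term $A$.** Let $y_j=E_j\phi$, so $|y_j|\le1$. For $y=X/M$ one has the identity
$$(X^2/M)''=2y\ddot X-y^2\ddot M+2M\dot y^2.$$
Summing it over the atoms of $E_j$ gives
$$(\|y_j\|^2)''=\int Q_j(2\phi y_j-y_j^2)+4\int S_jy_j\dot\phi+2\|\dot y_j\|^2.$$
Here $\dot y_j=E_j[\dot\phi+S_j(\phi-y_j)]$, so
$$2\|\dot y_j\|^2\ge\|E_j\dot\phi\|^2-8\|S_j\|^2.$$
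Also $(\int\phi)''=\int Q_0\phi+2\int S_0\dot\phi$. Using (8), we obtain
$$\ddot A\ge\frac18\sum_{j=0}^{J+1}\omega_j\|E_j\dot\phi\|^2+\int\dot\phi\,\theta-CH,\qquad\text{where }\ \theta=2S_0+\frac12\sum_{j=0}^{J+1}\omega_jy_jS_j.$$

Decompose the cross term by telescoping:
$$\int\dot\phi\,\theta=\sum_{j=0}^{J+1}\int\dot\phi\,(E_j\theta-E_{j-1}\theta)=\sum_{j=0}^{J+1}\int(E_j\dot\phi)(\theta-E_{j-1}\theta).$$
Apply $|ab|\le\frac{\omega_j}8a^2+\frac2{\omega_j}b^2$ to the $j$th term. This eliminates $\dot\phi$:
$$\ddot A\ge-CH-4\sum_{m=-1}^J\frac{\|\theta-E_m\theta\|^2}{\omega_m}.\tag{11}$$

For $j\le m$, multiplication by $y_j$ commutes with $E_m$. Therefore
$$\|\theta-E_m\theta\|\le C\sum_{i\le m}\omega_i\|s_i-E_ms_i\|+C\sum_{j>m}\omega_j\|S_j\|.$$
Cauchy–Schwarz, the bound $\sum_{j>m}\omega_j\le\omega_m$, and (8) now give
$$\frac{\|\theta-E_m\theta\|^2}{\omega_m}\le CJ\sum_{i\le m}\frac{\omega_i^2}{\omega_m}\|s_i-E_ms_i\|^2+CH.\tag{12}$$

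Write $s_i=p\dot F_i+e_i$. The error $e_i=p\dot x_i(1/x_i-\psi'(x_i))$ vanishes when $x_i\ge\frac12$. Hence
$$\|e_i\|^2\le Cp^2\sum_{0<x_i(a,c)<1/2}x_i^{p-2}\dot x_i^2\le Cp^22^{-p}\sum_{a,c}x_i\dot x_i^2.$$
We have $\sum_{m=i}^J\omega_i^2/\omega_m\le2^{J+1}\omega_i$ and $2^{J-p}\le1/k$. It follows that
$$\sum_{i\le m\le J}\frac{\omega_i^2}{\omega_m}\|s_i-E_ms_i\|^2\le Cp^2(W+G).$$
With (11) and (12), this gives
$$\ddot A\ge-CJ\,(H+p^2W+p^2G).\tag{13}$$

**Conclusion.** By (9), (10) and (13),
$$\ddot N\ge(\Gamma-CJp^2)\,W+\Big(\frac\Lambda{8p}-CJ\Gamma-CJ\Big)H+\Big(\frac\Lambda2-CJp^2\Big)G\ge0.$$
So $N$ is convex on $\mathcal X$.

### 3.4 The gradients

**Parts (a) and (b).** Only $A$ depends on $\phi$, and
$$f(a,c)=K_0(a,c)\Big(1+\frac14\sum_{j=0}^{J+1}\omega_j\,\mathbb E[y_j\mid a,\ c_0=c]\Big).$$
This is read as 0 when $K_0(a,c)=0$. The factor in parentheses lies in $[\frac12,\frac32]$. With (6), this proves (a).

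If $d(u,v)=0$, then $K_j(u,\cdot)=K_j(v,\cdot)$ for every $j$. For $j\le J$, the function $y_j$ depends only on the centers. So $f(u,c)$ and $f(v,c)$ differ only in the term $j=J+1$. That difference is at most $\omega_{J+1}/2\le1/(16k^2)$, which proves (b).

**Part (c).** Regard $\tilde N=A+\Gamma B+\Lambda R$ as a function of $\phi$ and of independent variables $z_i(a,c)$. At a point coming from $\mathcal X$, differentiate with respect to one variable $z_i(a,c)$, and write $x=x_i(a,c)$.

By (3), $\int|s_i|\le2px^{p-1}$ and $|\dot F_i|\le C|s_i|$. For $i'\ne i$, both $s_{i'}$ and $\dot F_{i'}$ vanish. The relevant first derivatives are
$$\Big(\int\phi\Big)'=\int S_0\phi,\qquad(\|y_j\|^2)'=\int S_j(2\phi y_j-y_j^2),\qquad(\|Y\|^2)'=\int S_mY^2+2\int Y\dot F_{i'},$$
where $Y=F_{i'}-E_mF_{i'}$. Using (7), we get
$$|\dot A|\le Cp\,\omega_ix^{p-1},\qquad|\dot B|\le CJp\,\omega_ix^{p-1}.$$
So $|\dot A+\Gamma\dot B|\le\frac14\Lambda\omega_i\kappa(x)$ when $C_2$ is large. By (5), the derivative $\nu_i(a,c)=\partial\tilde N/\partial z_i(a,c)$ satisfies
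$$0\le\nu_i(a,c)\le2\Lambda\omega_i\,\kappa(x_i(a,c)).\tag{14}$$
In particular, every row sum of $\nu_i$ is at most $8\Lambda\omega_i$.

To bound the column sums, suppose $\beta$ is optimal. Note that
$$\frac{\partial N}{\partial\beta_i(c)}=\sum_a\nu_i(a,c)-9\Lambda\omega_i.$$
Fix $i$, and let $c$ minimize $\beta_i(c)+T_i(c)$. For every $a$ we have $\beta_i(c)-T_i(a)\le\beta_i(a)-T_i(c)$, and hence $x_i(a,c)\le x_i(c,a)$. By (14) and (5), column $c$ has sum at most $8\Lambda\omega_i$. Thus $\partial N/\partial\beta_i(c)<0$, which forces $\beta_i(c)=1$.

By (2), $T_i(c)\ge0$ and $T_i(a)<1$ for all $a$. The choice of $c$ now gives $\beta_i(a)\ge1-T_i(a)>0$ for all $a$. No coordinate of $\beta$ is at its lower bound, so all partial derivatives in $\beta$ are nonpositive. Every column sum of $\nu_i$ is therefore at most $9\Lambda\omega_i$.

Finally,
$$\sum_b|g(a,b)|\le\sum_i\frac2{\rho\,\omega_i}\sum_b\big(\nu_i(a,b)+\nu_i(b,a)\big)\le\frac{34\Lambda(J+1)}\rho=O(\rho^{-1}\log^6k).$$
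This proves Proposition 5. ∎

## 4. Proof of Theorem 4

### 4.1 The fractional algorithm

Let $N^i$ be the function of Proposition 5 for radius $\rho_i$. Define
$$\mathbf N(\phi,d,\beta)=\sum_{i=0}^h\rho_i\,N^i(\phi^i,d,\beta^i).$$
The summands share $d$ and have separate variables $\phi^i,\beta^i$.

The state is $\xi_t=(\phi_t,d_t,\beta_t)$. Write $\mathbf f_t=\nabla_\phi\mathbf N(\xi_t)=(\rho_if^i_t)_i$ and $\mathbf g_t=\nabla_d\mathbf N(\xi_t)$. Initially $\phi_0=0$, $d_0=d_{Z_0}$, and $\beta_0$ minimizes $\mathbf N(0,d_0,\cdot)$. On request $t$, choose
$$\xi_t\in\arg\min\big\{\mathbf N(\phi,d,\beta)-\langle\mathbf f_{t-1},\phi\rangle-\langle\mathbf g_{t-1},d\rangle\ :\ d(u_t,v_t)=0\big\},$$
where $\phi$ ranges over its cube, $d$ over $\mathcal D$, and $\beta$ over its box.

**Lemma 6.** $\sum_t\|\mathbf f_t-\mathbf f_{t-1}\|_1\le O((h+1)\log^6k)\cdot\mathrm{OPT}$.

*Proof.* Let $d_t^*=d_{Z_t}$, which is feasible at step $t$. First-order optimality in $\phi$ and in $d$ gives
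$$\langle\mathbf f_{t-1}-\mathbf f_t,\phi_t\rangle=\|\mathbf f_t-\mathbf f_{t-1}\|_1,\qquad\langle\mathbf g_t-\mathbf g_{t-1},d_t^*-d_t\rangle\ge0.\tag{15}$$
Define the affine function
$$L_t(\phi,d)=\mathbf N(\xi_t)+\langle\mathbf f_t,\phi-\phi_t\rangle+\langle\mathbf g_t,d-d_t\rangle.$$
By convexity and the optimality of $\beta_t$, we have $L_t(\phi,d)\le\mathbf N(\phi,d,\beta)$ on the whole domain. In particular, $L_t-L_{t-1}$ is nonnegative at $(\phi_t,d_t)$. Evaluating this affine function at $(0,d_t^*)$ and using (15) gives
$$L_t(0,d_t^*)-L_{t-1}(0,d_t^*)\ge\|\mathbf f_t-\mathbf f_{t-1}\|_1.$$

Suppose $m_t$ processes move between $Z_{t-1}$ and $Z_t$. Only pairs that contain one of them change distance. By Proposition 5(c),
$$L_{t-1}(0,d_t^*)-L_{t-1}(0,d_{t-1}^*)\ge-O((h+1)\log^6k)\,m_t.$$

Add these two inequalities over $t=1,\dots,t'$. The left sides telescope to
$$L_{t'}(0,d_{t'}^*)-L_0(0,d_0^*)\le\min_\beta\mathbf N(0,d_{t'}^*,\beta)-\min_\beta\mathbf N(0,d_0^*,\beta).$$
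The right side is zero, because any two balanced assignments differ by a permutation of $V$. Since $\sum_tm_t\le4\,\mathrm{OPT}$, the lemma follows. ∎

### 4.2 Rounding

The rows $f^i_t(u_t,\cdot)$ and $f^i_t(v_t,\cdot)$ are nearly equal. We make them exactly equal with a sorted-$\ell_1$ proximal map, of the kind used in [5].

**Lemma 7.** For every integer $m\ge1$ and every $\delta>0$, there is a map $\mathcal G:\mathbb R^V\to\mathbb R^V_{\ge0}$ that is 1-Lipschitz in $\ell_1$ and has the following property. If $x\ge0$ has at most $m$ nonzero entries, then $x-m\delta\le\mathcal Gx\le x$ entrywise, and $|x_u-x_v|\le\delta$ implies $(\mathcal Gx)_u=(\mathcal Gx)_v$.

*Proof.* For a bijection $\pi:V\to\{1,\dots,n\}$, put $b_\pi(a)=\delta(m+1-\pi(a))_+$. Let $y=y(x)$ minimize
$$\tfrac12\|y-x\|_2^2+\max_\pi\langle b_\pi,y\rangle,$$
and set $\mathcal Gx=y_+$. The minimizer is unique and continuous in $x$. By optimality, $x-y$ is a convex combination of vectors $b_\pi$ for rankings $\pi$ that list $y$ in nonincreasing order. This gives the entrywise bounds.

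Suppose $y_u>\max(y_v,0)$. At most $m$ entries of $y$ are positive, so each such ranking has $\pi(u)\le m$ and $\pi(u)<\pi(v)$. Thus $b_\pi(u)\ge b_\pi(v)+\delta$, and $x_u-x_v>\delta$. This proves the implication.

On a level set of $y$, the sum of $b_\pi$ is the same for all these rankings. So on that set $y$ equals the average of $x$, minus a constant that depends only on the weak order of $y$. Hence $y(x)$ is a continuous selection from finitely many affine maps, each 1-Lipschitz in $\ell_1$. It is therefore 1-Lipschitz in $\ell_1$, and so is $y_+$. ∎

Apply Lemma 7 with $m=2k$ and $\delta=1/(16k^2)$ to each column $f^i_t(\cdot,c)$, and call the result $\hat f^i_t$. By (1) and Proposition 5(a), every row and every column of $f^i_t$ has at most $2k$ nonzero entries. So every row of $\hat f^i_t$ has sum at least $\frac12-4k^2\delta=\frac14$. By Proposition 5(b), processes at $d_t$-distance zero have equal rows of $\hat f^i_t$.

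We now use correlated sampling [11]. At the start, draw an infinite sequence of independent uniform pairs $(c_s,\tau_s)\in V\times[0,2]$. Let $\lambda^i_t(a)$ be the first $c_s$ with $\tau_s<\hat f^i_t(a,c_s)$.

Property 1 of Theorem 4 follows from Proposition 5(a). Property 2 holds because processes at distance zero receive equal labels, and each initial label lies on the process's own server.

For property 3, consider the first pair that $a$ accepts at time $t-1$ or at time $t$. The label of $a$ can change only if this pair is accepted at just one of the two times. This has probability at most $4\|\hat f^i_t(a,\cdot)-\hat f^i_{t-1}(a,\cdot)\|_1$. Lemmas 6 and 7 complete the proof. ∎

## 5. From labels to servers

Each label, including unused ones, is assigned to a server, and each process sits on the server of its label. A label change causes at most one migration directly. By Theorem 4(2), we can start from the initial assignment and never pay for communication. It remains to control the loads.

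### 5.1 Proof of Theorem 1

Use Theorem 4 with the single radius $\varepsilon/4$. By (1), each class has size at most $(1+\varepsilon/2)k$.

We rebalance as in [13]. While some server has load above $(2+\varepsilon)k$, move one of its nonempty classes $I$ to a server of load at most $k$. Consider the potential
$$\sum_{\text{servers}}\big(\text{load}-(2+\varepsilon/2)k\big)_+.$$
It starts at zero, and a label change raises it by at most 1. Moving $I$ lowers it by at least $\min(|I|,\varepsilon k/2)\ge\varepsilon|I|/3$. The total cost is therefore at most $(1+3/\varepsilon)\operatorname{ch}(\lambda)$. Its expectation is $O(\varepsilon^{-2}\log^6k)\cdot\mathrm{OPT}$. ∎

### 5.2 Proof of Theorem 2(a)

Use the single radius $\rho=\varepsilon/(2\ell)$. Write $d_t=\mathbb E\,d_Z$ for a random balanced $Z$. The expected number of processes that $Z$ separates from their labels is at most $\rho n=\varepsilon k/2$. So for some $Z$, assigning each label $c$ to server $Z(c)$ gives loads at most $(1+\varepsilon/2)k$.

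Switch to such an assignment whenever a load exceeds $(1+\varepsilon)k$. Each switch costs at most $n$, and more than $\varepsilon k/2$ label changes have occurred since the previous switch or the start. The total cost is $O(\ell/\varepsilon)\operatorname{ch}(\lambda)$, and Theorem 4 gives the claim. ∎

### 5.3 Proof of Theorem 2(b)

To avoid the factor $\ell$, we use small radii only on a small random part of $V$. We may assume that $1/\varepsilon$ is an integer and at least 10. It suffices to achieve capacity $(1+O(\varepsilon))k$.

**Profiles.** Let $\gamma=\varepsilon^2k$. Call a set *large* if its size is at least $\varepsilon k$. The *profile* of a family of disjoint sets is the multiset of the numbers $\lfloor|I|/\gamma\rfloor$ over its large sets $I$. Let $\Pi=O_\varepsilon(1)$ be the number of possible profiles of families with total size at most $2k$.

A profile $\pi'$ *refines* $\pi$ if its entries can be packed into bins whose sizes are the entries of $\pi$. Splitting the sets of a family refines its profile.

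A partition of $V$ *fits* if its profile can be packed into $\ell$ bins of size $k/((1-\varepsilon)\gamma)$. Refining the profile preserves this property. A partition that fits can be placed on the servers with loads at most $(1+3\varepsilon)k$. Indeed, the large sets contribute at most $\frac{1+\varepsilon}{1-\varepsilon}k$ per server, and the other sets can be added greedily.

**The partition.** Apply Theorem 4 with
$$h=\lceil\log_2\ell\rceil,\qquad\rho_i=2^{-i}\rho,\qquad\rho=\frac{\varepsilon^2}{384\,\Pi^3\ln n}.$$
The *level-$i$ cells* are the classes of the tuple $(\lambda^0,\dots,\lambda^i)$. This tuple is the cell's *name*, and its last entry is the cell's *center*. Let $V_c$ be the possibly empty level-0 cell with center $c$. By (1), $|V_c|\le2k$.

At the start, independently of the labelings, draw independent depths $D_c\in\{0,\dots,h\}$ for $c\in V$, with $\Pr[D_c\ge i]=2^{-i}$ for $i\le h$. The *sampled partition* splits each $V_c$ into its level-$D_c$ cells.

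**Lemma 8.** Fix a time and the labelings. The level-$h$ partition fits. The sampled partition fits with probability at least $1-n^{-2}$ over the depths.

*Proof.* Draw a balanced $Z$ with $\mathbb E\,d_Z=d_t$. Call a cell *bad* if it is large and $Z$ separates more than an $\varepsilon$-fraction of it from its center. By Markov's inequality, a level-$i$ cell is bad with probability at most $\rho_i/\varepsilon$. A partition into cells that are not bad fits: place each large cell on the $Z$-server of its center.

There are at most $\ell/\varepsilon$ large level-$h$ cells. The probability that one of them is bad is at most $\rho/\varepsilon^2\le\frac14$. This proves the first claim.

Let $X_c$ be the first level at which $V_c$ contains no bad cell, or $\infty$ if there is none. At each level, $V_c$ contains at most $2/\varepsilon$ large cells. Looking at level $j-1$ gives
$$\Pr[X_c\ge j]\le4\rho\,2^{-j}/\varepsilon^2\qquad(1\le j\le h).$$

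Let $\pi_{c,i}$ be the profile of the level-$i$ cells in $V_c$. For a pair $\tau=(\pi,\pi')$ of distinct profiles, let $W_\tau$ consist of those $c$ with $\pi_{c,0}=\pi$ and $\pi_{c,j}=\pi'$ for some $j$. Let $j(c,\tau)\ge1$ be the least such $j$, and put
$$\mu_\tau=\sum_{c\in W_\tau}2^{-j(c,\tau)}.$$

Say that $c$ *demands* $\tau$ if $X_c<\infty$ and $(\pi_{c,0},\pi_{c,X_c})=\tau$. This implies $c\in W_\tau$ and $X_c\ge j(c,\tau)$. So the number $q_\tau$ of demands for $\tau$ has mean at most $4\rho\mu_\tau/\varepsilon^2$. By Markov's inequality and a union bound, we can fix a $Z$ for which all $X_c$ are finite and
$$q_\tau\le16\,\Pi^2\rho\,\mu_\tau/\varepsilon^2\quad\text{for all }\tau.$$
The partition that splits each $V_c$ at level $X_c$ fits.

For the analysis only, color each $c$ independently with a uniformly random profile. Say that $c\in W_\tau$ *supplies* $\tau=(\pi,\pi')$ if its color is $\pi'$ and $D_c\ge j(c,\tau)$. Each $c$ supplies at most one pair.

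The number of suppliers of $\tau$ is a sum of independent indicators with mean $\mu_\tau/\Pi\ge24\,q_\tau\ln n$. If $q_\tau\ge1$, a Chernoff bound shows that it is less than $q_\tau$ with probability at most $n^{-3}$. At most $n$ pairs are demanded. So with probability at least $1-n^{-2}$, the demands can be matched to distinct suppliers of the same pairs.

This matching preserves level-0 profiles. Extend it to a permutation $c\mapsto c'$ of $V$ that preserves level-0 profiles. Then $\pi_{c',D_{c'}}$ refines $\pi_{c,X_c}$ for every $c$. If $c$ demands a pair, this holds by the definition of a supplier. Otherwise it holds because $\pi_{c,X_c}=\pi_{c,0}=\pi_{c',0}$. Hence the sampled partition fits. ∎

The algorithm uses the sampled partition when it fits, and the level-$h$ partition otherwise. Call the parts *items*.

We bound how often the name of a process's item changes. Condition on the labelings. Let $r_t$ be the number of label changes at step $t$, where a change at level $i$ has weight $2^{-i}$. If $r_t=0$, no name changes. Otherwise $r_t\ge2^{-h}\ge1/n$.

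The expected number of name changes in the sampled partition is at most $r_t$. The event that it fails to fit at time $t-1$ or $t$ adds at most $2n^{-2}\cdot n\le2r_t$. By Theorem 4, the expected total number of name changes is at most
$$3\,\mathbb E\sum_tr_t=O_\varepsilon(\log\ell\cdot\log n\cdot\log^6k)\cdot\mathrm{OPT}.\tag{16}$$

**Maintaining the packing.** It remains to pay $O_\varepsilon(1)$ migrations per name change. Following [16, 10], we use the sensitivity theorem of Cook, Gerards, Schrijver and Tardos [9], in this form:

> For each integer matrix $\mathsf A$ there is a constant $C_{\mathsf A}$ with the following property. If $x$ is a nonnegative integer solution of $\mathsf Ax=b$, and $\mathsf Ax'=b'$ has a nonnegative integer solution, then it has one with $\|x-x'\|_\infty\le C_{\mathsf A}(\|b-b'\|_\infty+2)$.

Names are assigned to servers, as labels were before. The name of each possibly empty item $I$ has a *record* $s$, initially $\lfloor|I|/\gamma\rfloor$. After the name changes of a step, reset $s$ to the current value of $\lfloor|I|/\gamma\rfloor$ if there have been at least $\gamma$ arrivals and departures since its last reset. Thus $\big||I|-\gamma s\big|\le2\gamma$.

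Call an item *big* if $s\ge1/\varepsilon$. A big item has $|I|/(\gamma s)\in[1-2\varepsilon,1+2\varepsilon]$. Every other item has size at most $2\varepsilon k$.

Since the partition fits, the big items can always be placed so that the records on each server sum to at most $\frac{1+3\varepsilon}{(1-2\varepsilon)\varepsilon^2}$. We maintain such a placement; the initial assignment is one. In it, the big items on a server have total size at most
$$K=\frac{(1+2\varepsilon)(1+3\varepsilon)}{1-2\varepsilon}\,k.$$

A *pattern* is a feasible multiset of big records for one server. Let $x$ count the servers with each pattern. Then $\mathsf Ax=b$, where $\mathsf A$ depends only on $\varepsilon$, and $b$ lists $\ell$ and the number of big items with each record.

Suppose $q\ge1$ records are reset in a step. Each entry of $b$ changes by at most $q$, and the new system is solvable. By the sensitivity theorem, all but $O_\varepsilon(q)$ servers can keep their patterns and hold no reset name. Repack the big items of the other servers into the remaining patterns. This costs $O_\varepsilon(qk)=O_\varepsilon(q\gamma)$, which is $O_\varepsilon(1)$ per name change overall.

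Finally, while some server has load above $K+2\varepsilon k$, move one of its nonempty items that is not big to a server of load at most $k$. Such a move lowers $\sum(\text{load}-K)_+$ by exactly its cost. Every other migration raises this potential by at most 1. So these moves at most double the total cost. With (16), this proves Theorem 2(b). ∎

## 6. No augmentation

### 6.1 Proof of Theorem 3(a)

We construct a packing instance whose solutions form an expander code, in the spirit of [17], and reveal a random codeword one bit at a time. Assume $\ell$ is large. Let $m=\lfloor\ell/2\rfloor$ and $\Delta=64$.

**The code.** Take the union of $\Delta$ independent random perfect matchings between two sets of $m$ nodes. For $s\le m$, the probability that some $s$ nodes span at least $3s/2$ edges is at most
$$\binom{2m}s2^{\Delta s}(s/m)^{3s/2}\le\big(2^{\Delta+1}e\sqrt{s/m}\big)^s.$$
For a small absolute constant $\eta>0$, the sum of these bounds over $1\le s\le\eta m$ is less than 1. Fix a multigraph with no such set of at most $\eta m$ nodes, and order its $64m$ edges.

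Give each edge $e$ of the $i$th matching the weight $w_e=i$. For an orientation $o$, let $b_v(o)<2^{12}$ be the total weight directed into $v$.

Suppose $o\ne o'$ and $b(o)=b(o')$. The weights at each node are distinct and positive. So a node incident to an edge where $o$ and $o'$ differ is incident to at least three such edges. By the choice of the graph, $o$ and $o'$ differ on at least $\eta m$ edges.

**The packing instance.** By Bose and Chowla [6], there are positive integers $t_e\le m^{O(1)}$ such that all multisets of $\Delta$ edges have distinct $t$-sums. Let $S=\lfloor k/(2\Delta+2)\rfloor$ and $M=2^{13}$. Given $b=b(o)$, divide $V$ into the following blocks, by a rule that depends only on $b$:

- For each edge $e$, a *light* block of size $S+Mt_e$ and a *heavy* block of size $S+Mt_e+w_e$.
- For each node $v$, an *anchor* of size $k-\sum_{e\ni v}(S+Mt_e)-b_v$.
- If $\ell$ is odd, one further block of size $k$.

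The sizes sum to $n$. If $k\ge\ell^{C_0}$ with $C_0$ large, each light or heavy block has size in $[S,S+S/\Delta)$. Each anchor then leaves free space in $[\Delta S,(\Delta+1)S)$, which is less than $k/2$.

Consider a balanced assignment that splits no block. The anchors are on distinct servers, and each shares its server with exactly $\Delta$ edge blocks. Reducing modulo $M>\Delta^2$ shows that the heavy blocks with anchor $v$ have total weight $b_v$. The choice of the $t_e$ then shows that anchor $v$ has exactly one block of each edge incident to $v$.

Direct each edge toward the anchor that holds its heavy block. This gives an orientation $o'$ with $b(o')=b$. Conversely, every such orientation gives a balanced assignment that splits no block.

**The requests.** In each phase, draw $o$ uniformly and form the blocks. The phase has stages $i=0,\dots,64m$. Stage $i$ makes $n$ passes over a list consisting of:

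- a fixed spanning tree of each block;
- for each of the first $i$ edges, a request joining its heavy block to the anchor of its head under $o$.

The offline cost of the phase is at most $n$.

Fix a deterministic algorithm and the earlier phases. In stage $i$, either the algorithm pays at least $n$, or some pass is free. In the second case, its assignment during the first free pass defines an orientation $o_i$. This orientation has $b(o_i)=b(o)$ and agrees with $o$ on the first $i$ edges. In the first case, let $o_i$ be a fixed default orientation.

Call $i<64m$ a *mistake* if $o_i$ and $o$ disagree on edge $i+1$. The orientation $o_i$ is determined by $b(o)$ and the first $i$ directions of $o$. So $b(o)$ and the set of mistakes determine $o$.

There are at most $2^{24m}$ vectors $b$. By the entropy bound on binomial sums, there are at most $2^{31m}$ sets of at most $6.4m$ mistakes. There are $2^{64m}$ orientations. Hence, with probability at least $\frac12$, there are more than $6.4m$ mistakes.

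If $i$ is a mistake, then stages $i$ and $i+1$ together cost $\Omega(n)$. This is immediate if one of them has no free pass. Otherwise $o_i\ne o_{i+1}$, so the two orientations differ on at least $\eta m$ edges. For each such edge, its heavy block or one of its two anchors has changed server. Thus at least $\eta m/\Delta$ blocks of size at least $S$ have moved.

The expected cost per phase is therefore $\Omega(n\ell)$. Repeating independent phases and applying Yao's principle proves the claim. For $k=\lceil\ell^{C_0}\rceil$, the bound is $n^{\Omega(1)}$. ∎

### 6.2 Proof of Theorem 3(b)

We use a branching form of weighted majority [12]. Maintain a mass function on balanced assignments, initially a unit mass on $Z_0$. On each request, all assignments that separate its endpoints simultaneously give up their mass. An assignment that gives up mass $\mu$ sends $\mu/n^2$ to each of the at most $n^2/2$ assignments obtained from it by one swap.

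The algorithm keeps its assignment distributed in proportion to the mass, and moves after serving the request. Let $q_t$ be the fraction of mass that separates request $t$.

The total mass is multiplied by at most $1-q_t/2$. An assignment that does not separate the request loses no probability. So consecutive distributions are within total variation distance $q_t$. With an optimal coupling, step $t$ has expected cost at most $(n+1)q_t$.

To bound the mass from below, follow one assignment $Y$, starting at $Z_0$. If $Y$ separates request $t$, then $Y\ne Z_t$. Choose a process $a$ with $Y(a)\ne Z_t(a)$. Since both assignments are balanced, there is a process $b$ with $Y(b)=Z_t(a)\ne Z_t(b)$. Swap $a$ and $b$ in $Y$. This reduces the Hamming distance from $Y$ to $Z_t$.

That distance increases only through migrations of $Z$, so $Y$ makes at most $4\,\mathrm{OPT}$ swaps. The final mass is therefore at least $n^{-8\,\mathrm{OPT}}$. It follows that $\sum_tq_t\le16\ln n\cdot\mathrm{OPT}$, and the expected cost is $O(n\log n)\cdot\mathrm{OPT}$. ∎
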